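\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}\newcommand{\sW}{\mathsf W}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Colored HOMFLY-PT polynomials as a complete invariant]
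{Colored HOMFLY-PT polynomials classify hyperbolic knots with a unitary arc on the canonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ooguri--Vafa partition function of colored HOMFLY-PT polynomials is a complete invariant, up to orientation, of the hyperbolic knots whose canonical curve of $\SL_2(\C)$-characters contains an arc of $\SU(2)$-characters. In particular, Vassiliev invariants classify these knots up to orientation.

The class contains all hyperbolic two-bridge knots and all hyperbolic knots with a single component of irreducible characters. We show that it also contains generic highly twisted knots modelled on any convex polytope.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The colored HOMFLY-PT polynomials $H_R$ of a knot $K\subset S^3$ are collected in the Ooguri--Vafa partition function
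\begin{equation}
Z_K=\sum_R H_R(K;q,A)\,s_R(\bar p).
\end{equation}
For torus knots this function is understood completely. Brini--Eynard--Mari\~no \cite{BEM} found a spectral curve for it, and Borot--Eynard--Orantin \cite{BEO} proved the topological recursion on that curve. Dunin-Barkowski--Kazarian--Popolitov--Shadrin--Sleptsov \cite{DKPSS} then identified the whole output of the recursion with an extension of $Z_K$. A large body of work asks which geometry stands behind $Z_K$ for other knots; see \cite{AV,GJKS} and, recently, \cite{HS,WZ}.

We address the most basic form of this question: does $Z_K$ remember the knot? The Taylor coefficients of $H_R(K;e^h,e^{Nh})$ are Vassiliev invariants. So a positive answer is a case of the conjecture that Vassiliev invariants distinguish knots \cite[Conjecture 2.5]{Oht}, in its unoriented form.

Call a hyperbolic knot \emph{admissible} if the component of its character variety through the hyperbolic structure contains infinitely many $\SU(2)$-characters. Our main result is that \emph{two admissible knots with the same Ooguri--Vafa partition function are isotopic as unoriented knots}. Moreover, any other hyperbolic knot with the same partition function has strictly larger volume. Orientation cannot be recovered, since reversing $K$ does not change $Z_K$.

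The theorem falls short of covering all hyperbolic knots. Chinburg--Reid--Stover \cite{CRS} conjectured, on the basis of many computed examples, that every hyperbolic knot is admissible. We neither use nor vouch for this conjecture. Admissibility is known for hyperbolic two-bridge knots \cite{Por,PW}. By \cite{KM} it also holds whenever all irreducible characters lie on one component. In Section~\ref{sec:ex} we prove it for families of knots with arbitrarily complicated diagrams.

The proof uses all ranks $N$ at once. At roots of unity, the $\SU(N)$ invariants see the boundary holonomies of certain unitary representations. Volume rigidity shows that the symmetric powers of a unitary point of the canonical curve are among them. Their infinitesimal deformations determine the complex distances between the lifts of the core geodesic in long Dehn fillings. These distances determine the Kleinian group.

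Several ideas come from earlier work.
\begin{itemize}
\item The microlocal study of the knot state and of handlebody pairings is due, for $\SU(2)$, to Charles--March\'e \cite{CM} and Detcherry \cite{Det}.
\item Combining volume rigidity with Dehn fillings to show that boundary values determine a representation is Dunfield's method \cite{Dun}.
\item Ortholengths were studied by Meyerhoff \cite{Mey} and Dowty \cite{Dow}. Our Poincar\'e series is in the style of Kudla--Millson \cite{KuM}.
\end{itemize}
The closest result we know of is the recent preprint \cite{QHT}, which detects hyperbolic link complements by quantum higher Teichm\"uller invariants. It concerns different invariants and we do not use it. Its proof also passes through commensurability, so Sections~\ref{sec:leg} and~\ref{sec:rec} may overlap with it in substance.

\subsection{Organization of the paper}
Section~\ref{sec:main} states the main theorem and derives it from four technical results. They are proved, independently of one another, in Sections~\ref{sec:micro}--\ref{sec:rec}. Section~\ref{sec:ex} constructs admissible knots and is not needed for the main theorem.

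\section{The canonical curve and the main theorem}\label{sec:main}

\subsection{Notation}
Knots are oriented and zero-framed. For a knot $K$ let $X$ be its exterior, $\pi$ its group, and $P=\la\mu,\lambda\ra$ the peripheral subgroup. Objects attached to a second knot $K'$ are primed, and we identify $P'$ with $P$. The \emph{peripheral character} of a representation is the character of its restriction to $P$. ``Almost all'' means all but finitely many.

Let $K$ be hyperbolic. Lift its orientation-preserving holonomy to $\SL_2(\C)$ so that $\mu$ has trace $2$; then $\lambda$ has trace $-2$ \cite{Cal}. This character lies on a unique component of the character variety, the canonical curve. We parametrize a dense part of it by an algebraic family of representations $\rho_c$, where $c$ runs over an irreducible curve $C$. By \cite{Thu,NZ} we can do this so that the holonomy is a smooth point $c(0)$ with a local coordinate $u$, and
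\begin{equation}\label{eq:uv}
\rho_{c(u)}(\mu)=\begin{pmatrix}e^{u/2}&1\\0&e^{-u/2}\end{pmatrix},\qquad
\rho_{c(u)}(\lambda)=-\begin{pmatrix}e^{v(u)/2}&*\\0&e^{-v(u)/2}\end{pmatrix},\qquad
v(0)=0,\quad \frac{dv}{du}(0)\notin\R .
\end{equation}
``Large $n$'' will mean a large odd integer. For such $n$ the equation $u+nv(u)=2\pi i$ has a unique small solution $u_n$. Put $c_n=c(u_n)$. Then $\rho_{c_n}$ kills $\mu\lambda^n$ and is the holonomy of the filled manifold $Y_n$, a hyperbolic homology sphere. The manifolds $Y_n$ converge geometrically to $S^3\setminus K$, and $\vol Y_n\to\vol K$.

\begin{definition}
A point $c\in C$ is \emph{unitary} if $\rho_c$ is conjugate into $\SU(2)$. A hyperbolic knot is \emph{admissible} if $C$ has infinitely many unitary points.
\end{definition}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $K$ and $K'$ be hyperbolic knots with $Z_K=Z_{K'}$, and let $K$ be admissible. If $K'$ is admissible, or if $\vol K'\le\vol K$, then $K$ and $K'$ are isotopic as unoriented knots.
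\end{theorem}

\begin{corollary}
Admissible knots with the same rational Vassiliev invariants are isotopic as unoriented knots.
\end{corollary}

\subsection{Symmetric powers}
Let $\iota\colon\SL_2\to\SL_N$ be the irreducible representation, and let $T\subset\SU(N)$ be the diagonal torus. Under $\iota$ we have $\mathfrak{sl}_N=\bigoplus_{k=1}^{N-1}V_k$, where $V_k=\mathrm{Sym}^{2k}\C^2$.

Call $\sigma\colon\pi\to\SL_N(\C)$ \emph{regular} if it is irreducible, $\sigma(\mu)$ has distinct eigenvalues, $H^1(\pi;\mathfrak{sl}_N)$ injects into $H^1(\la\mu\ra;\mathfrak{sl}_N)$, and the eigenvalues of $\mu$ are local coordinates on the character variety at $\sigma$. Menal-Ferrer and Porti \cite{MP} proved that at $\iota\rho_{c(0)}$ the space $H^1(\pi;\mathfrak{sl}_N)$ has dimension $N-1$ and the coefficients of the characteristic polynomial of $\mu$ are local coordinates. These conditions are Zariski open, so $\iota\rho_c$ is regular for almost all $c$.

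Near a regular unitary representation, the conjugacy classes of unitary representations form an analytic family $\sigma_m$ with
\begin{equation}\label{eq:F}
\sigma_m(\mu)=m\in T,\qquad \sigma_m(\lambda)=F(m)\in T .
\end{equation}

For almost all $c$, only the zero weight line of $V_k$ contributes to $H^1(P;V_k)$. Periods along $\mu$ and $\lambda$ then identify this space with $\C^2$, up to a scalar. The image of $H^1(\pi;V_k)$ is a line $\ell_k(c)\subset\C^2$, which depends rationally on $c$. For $\sigma=\iota\rho_c$, the complexified graph of $dF$ is $\bigoplus_{k<N}\ell_k(c)$.

The line $\ell_k(c)$ is defined and holomorphic near $c_n$ for \emph{every} $k\geq1$. Indeed, $H^1(Y_n;V_k)=0$ by Raghunathan's theorem \cite{Rag}. Hence $H^1(\pi;V_k)$ has the minimal dimension $1$ at $c_n$ and injects into $H^1(P;V_k)$.

For two hyperbolic knots, let $\Delta\subset C\times C'$ be the Zariski closure of the germ $\{(c(u),c'(u))\}$. It is an irreducible curve, and it is the diagonal when $K'=K$.

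Finally, let $\nu$ be the traceless part of $\rho_{c(u)}(\mu)$. For $g\in\pi$ write $g\nu=\rho_{c(u)}(g)\,\nu\,\rho_{c(u)}(g)^{-1}$, and put
\begin{equation}
\Phi_g(u)=\tr(\nu\cdot g\nu).
\end{equation}
This function depends only on $PgP$, and $\Phi_{g^{-1}}=\Phi_g$.

\subsection{The technical results}

\begin{theorem}\label{thm:A}
Let $K,K'$ be any knots with $Z_K=Z_{K'}$. Let $\sigma\colon\pi\to\SU(N)$ be regular, with $\sigma(\mu)$ of finite order. Suppose that every $\SU(N)$-representation of $\pi$ with the peripheral character of $\sigma$ is conjugate to $\sigma$. Then $\pi'$ has an $\SU(N)$-representation with this peripheral character.
\end{theorem}

In the next three statements $K$ and $K'$ are arbitrary hyperbolic knots.

\begin{proposition}\label{prop:B}
Let $c^1,c^2,\dots$ be distinct unitary points of $C$, and let $\sigma^i\colon\pi'\to\SU(N)$ have the peripheral character of $\iota\rho_{c^i}$.
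\begin{enumerate}
\item[(a)] We have $\vol Y_n\le\vol Y'_n$ for large $n$.
\item[(b)] If equality holds for all large $n$, then $K$ and $K'$ have the same germ $v(u)$. Moreover, for infinitely many $i$ the representation $\sigma^i$ is conjugate to some $\iota\rho'_{c'}$ with $(c^i,c')\in\Delta$.
\item[(c)] If $N=2$ and $\vol K'\le\vol K$, then $K'$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:C}
Suppose that $K$ and $K'$ have the same germ $v(u)$, that $n$ is large, and that $\ell_k(c_n)=\ell'_k(c'_n)$ for all $k\ge2$. Then
\begin{equation}\label{eq:spec}
\{\Phi_g(u_n):g\in\pi\}=\{\Phi'_g(u_n):g\in\pi'\}.
\end{equation}
\end{proposition}

\begin{theorem}\label{thm:D}
If $K$ and $K'$ have the same germ $v(u)$, and \eqref{eq:spec} holds for all large $n$, then they are isotopic as unoriented knots.
\end{theorem}

\subsection{Proof of the main theorem}
Fix $N$. Apply Proposition~\ref{prop:B}(b) with $K'=K$. It shows that, for almost all unitary $c$, the representation $\iota\rho_c$ is up to conjugacy the only $\SU(N)$-representation of $\pi$ with its peripheral character. For almost all $c$ it is also regular. Let $m_c\in T$ be its meridian.

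The same uniqueness holds for the representations $\sigma_m$ of \eqref{eq:F} with $m$ close to $m_c$. Otherwise, by compactness, competitors would accumulate at $\iota\rho_c$, where the meridian is a local coordinate. Theorem~\ref{thm:A} therefore applies to all such $m$ of finite order. These are dense, so compactness gives:
\begin{equation}\label{eq:star}
\text{for all $m$ near $m_c$, there is a representation $\pi'\to\SU(N)$ with $(\mu,\lambda)\mapsto(m,F(m))$.}
\end{equation}

Take $N=2$ and $m=m_c$. By Proposition~\ref{prop:B}(c), the knot $K'$ is admissible under either hypothesis of the theorem. So the roles of the two knots can be exchanged, and part (a) gives $\vol Y_n=\vol Y'_n$ for large $n$.

Now part (b) applies for every $N$. The germs $v$ agree, so $\rho_c|_P=\rho'_{c'}|_P$ on $\Delta$. For almost all unitary $c$, every $\SU(N)$-representation of $\pi'$ with the peripheral character of $\iota\rho_c$ is conjugate to one of the finitely many $\iota\rho'_{c'}$ with $(c,c')\in\Delta$, and all of these are regular.

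By \eqref{eq:star} and compactness, the graph of $F$ near $m_c$ lies in the union of the graphs of the corresponding maps $F'$. By analyticity it coincides with one of them. Hence, for $k<N$, we have $\ell_k(c)=\ell'_k(c')$ at infinitely many points of $\Delta$, and so identically on $\Delta$.

Since $N$ is arbitrary and $(c_n,c'_n)\in\Delta$, we get $\ell_k(c_n)=\ell'_k(c'_n)$ for all $k$ and all large $n$. Proposition~\ref{prop:C} and Theorem~\ref{thm:D} finish the proof.\qed

\section{Unitary representations seen by the partition function}\label{sec:micro}

In this section we prove Theorem~\ref{thm:A}.

\subsection{Guide to the proof}
We write a linear combination of colored invariants as a pairing of two states on a Heegaard surface. The states are concentrated on two Lagrangians, whose intersection points are representations of the knot group. The pairing is negligible when there is no relevant intersection point. The main work is to show that it is not negligible when there is exactly one and it is transverse. For this we use only the skein algebra and a harmonic oscillator built from it.

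\subsection{Notation and conventions}
We may assume $m=\sigma(\mu)=\exp(2\pi i\xi)$ with $\xi$ in the open alcove. Let $r$ run over the large multiples of the order of $m$, and put $\hbar=1/r$. We use the unitary $\SU(N)$ Reshetikhin--Turaev theory at $q=e^{\pi i/r}$ \cite{Tur,Wen}. Its invariants of $K\subset S^3$ are the numbers $H_R(K;q,q^N)$.

Colors are labelled by highest weights shifted by the Weyl vector. Let $e_b$ be the state of a solid torus whose core has color $b$. Orientations are chosen so that a meridian colored by a representation $V$ acts on $e_b$ by $\tr_V\exp(2\pi ib/r)$. A sequence is \emph{negligible} if it is $O(\hbar^M)$ for all $M$, and $\approx$ means equality up to a negligible sequence.

Consider the skein module of ribbon graphs in a $3$-manifold, over the ring of rational functions of $q^{1/N}$ regular at $1$. Its specialization at $1$ is the coordinate ring of the $\SL_N$-character scheme \cite{Sik}. We call the image of a skein in this ring its \emph{symbol}. For a surface $\Sigma$, the commutator of skeins in $\Sigma\times I$ induces Goldman's bracket \cite{Gol}.

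A skein in $\Sigma\times I$ acts on the Hilbert space of $\Sigma$, with norm bounded in $r$. Indeed, in Morse position it is a fixed composition of cups, caps, coupons and unitary isotopies. Every loop $\gamma$ in $\Sigma$ is represented by a knot with one minimum and one maximum. With the fundamental color, this knot gives an operator $\hat\gamma$ with symbol $\tr\gamma$ and $\|\hat\gamma\|\le N$. Its adjoint is a skein with symbol $\tr\gamma^{-1}$.

\subsection{Two states}
Write $X=\sH\cup_\Sigma\sW$, where $\sH$ is a handlebody of odd genus $g\ge3$ and $\sW$ is $\partial X\times I$ with $g-1$ one-handles. Let $\psi$ be the state of $\sH$. Let $\psi'$ be the image of $e_{r\xi}$ under the cobordism $\sW$. Normalize both to unit length; the normalizing factors are bounded above and below by powers of $r$.

Let $\cM$ be the space of $\SU(N)$-characters of $\pi_1\Sigma$. Let $\Lambda\subset\cM$ consist of those that extend over $\sH$. Let $\Lambda'\subset\cM$ consist of those that extend over $\sW$ with $\mu$ conjugate to $m$. The same conditions define ideals $I$ and $I'$ in the coordinate ring of the character scheme of $\Sigma$.

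At $\sigma$ these schemes are smooth, and $\Lambda,\Lambda'$ are Lagrangian submanifolds of the even dimension $d=(g-1)(N^2-1)$. By Mayer--Vietoris, the intersection of their complexified tangent spaces is the kernel of $H^1(\pi;\mathfrak{sl}_N)\to H^1(\la\mu\ra;\mathfrak{sl}_N)$. So they are transverse at $\sigma$.

\begin{lemma}\label{lem:states}
\begin{enumerate}
\item[(a)] Every element of $I$ is the symbol of a skein that annihilates $\psi$.
\item[(b)] There is a probability measure with support $\Lambda$ such that, for every skein $S$, the number $\la\psi,S\psi\ra$ tends to the integral of the symbol of $S$.
\end{enumerate}
The same holds for $\psi'$, $I'$, $\Lambda'$.
\end{lemma}

\begin{proof}
(a) The skein module of $\Sigma\times I$ surjects onto those of $\sH$ and $\sW$. So a skein whose symbol vanishes on the character scheme of $\sH$, or of $\sW$, can be corrected by a multiple of $q^{1/N}-1$ to become zero in that manifold. In addition, the meridian colored by $V$ acts on $\psi'$ by the constant $\tr_Vm$.

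(b) The number $\la\psi,S\psi\ra$ is the normalized invariant of $S$ in the double of $\sH$. It is computed by projecting the strands that cross each of the $g$ doubled meridian discs onto invariants. These projectors converge to the classical ones. So the limit is the Haar integral over $\SU(N)^g$.

For $\psi'$ the same procedure integrates over the $g-1$ free generators and leaves a skein in $\partial X\times I$. For $b$ at bounded distance from $r\xi$, the curve $\lambda\mu^j$ sends $e_b$ to $\sum_\omega\omega(m)^je_{b+\omega}+O(\hbar)$, where $\omega$ runs over the weights of $\C^N$. As $m$ has distinct eigenvalues, the symbols of these curves generate all Laurent polynomials on $\{m\}\times T$. The expectation in $e_{r\xi}$ tends to the constant term, which is the Haar integral over $T$.
\end{proof}

\subsection{A symbolic calculus}
Let $S=(S_1,\dots,S_p)$ be the real and imaginary parts of finitely many operators $\hat\gamma$ whose symbols generate the coordinate ring. They embed $\cM$ in $\R^p$. For $f\in C^\infty_c(\R^p)$ define the Weyl calculus
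\[
\Op(f)=\int\hat f(t)\,e^{it\cdot S}\,dt .
\]
It depends only on the restriction of $f$ to a fixed ball, and on polynomials it is symmetrization \cite{And}. Let $\cA$ be the space of operator sequences with an asymptotic expansion $\sum_j\hbar^j\Op(f_j)$ in norm. We call $f_0|_\cM$ the symbol. Fix a small connected neighborhood $U\subset\cM$ of $\sigma$, to be shrunk when necessary.

\begin{lemma}\label{lem:calc}
\begin{enumerate}
\item[(a)] The space $\cA$ is a $*$-algebra that contains all skeins. The product is given by bidifferential operators, symbols multiply, and $\frac i\hbar[\cdot,\cdot]$ induces a nonzero real multiple of Goldman's bracket. Smooth functions of self-adjoint elements lie in $\cA$ and have the expected symbols and supports.
\item[(b)] We have $\limsup\|\Op(f)\|\le\max_\cM|f|$. If $f$ vanishes near $\cM$, then $\Op(f)\approx0$.
\item[(c)] If $f$ is supported near $U$ and vanishes on $\cM$, then $\Op(f)\in\hbar\cA$. If $\|\Op(f)\|\to0$, then $f|_U=0$.
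\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every skein has an expansion in powers of $\hbar$ whose coefficients are polynomials in $S$. Each commutator gains a factor $\hbar$. Taylor's formula therefore expands $e^{it\cdot S}Re^{-it\cdot S}$, for a skein $R$, in the same way, with coefficients polynomial in $t$. By unitarity the remainders grow at most polynomially in $t$.

Duhamel's formula now gives expansions of the same kind,
\[
e^{it\cdot S}e^{is\cdot S}=(1+\hbar\cdots)\,e^{i(t+s)\cdot S},\qquad
\partial_{t_j}e^{it\cdot S}=i(S_j+\hbar\cdots)\,e^{it\cdot S}.
\]
The second one trades polynomials in $S$ for derivatives in $t$, and integration gives the product formula. For self-adjoint $R\in\cA$ one constructs $e^{itR}$ order by order, with bounds polynomial in $t$. Fourier inversion then gives smooth functions of $R$.

(b) Modulo null sequences the $S_j$ commute. A point of their joint spectrum is a character with $|\tr\gamma|\le N$ for all $\gamma$. A semisimple representation with bounded character is unitarizable, so the point lies in $\cM$. This gives the bound. If $f$ vanishes near $\cM$, choose $\chi$ vanishing on $\cM$ and equal to $1$ near the support of $f$. Then $\Op(f)\approx\Op(\chi)\Op(f)$ and $\|\Op(\chi)\|\to0$.

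(c) The scheme is smooth along $U$, so in the first claim $f$ is a combination of its defining equations. For the second claim, Lemma~\ref{lem:states}(b) shows that the joint spectrum contains $\sigma$. For real $h$ supported near $U$, conjugation by $e^{i\Op(h)/\hbar}$ acts on symbols by the Hamiltonian flow of $h$, up to $O(\hbar)$. So the joint spectrum is invariant under these flows and contains $U$.
\end{proof}

As usual, operators can be inverted microlocally where their symbols do not vanish. By Lemma~\ref{lem:states}(a), the states $\psi$ and $\psi'$ are microsupported in $\Lambda$ and $\Lambda'$. An identity holds \emph{on $U$} if it holds up to negligible terms after applying any $\Op(\chi)$ whose support meets $\cM$ inside $U$. For $R\in\cA$, Lemma~\ref{lem:states} gives
\begin{equation}\label{eq:ann}
R\psi\in\hbar\cA\psi\ \text{ on }U\quad\Longleftrightarrow\quad\text{the symbol of $R$ vanishes on }\Lambda\cap U,
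\end{equation}
and likewise for $\psi'$.

\subsection{Non-vanishing at a transverse intersection}

\begin{proposition}\label{prop:nonv}
Let $U\cap\Lambda\cap\Lambda'=\{\sigma\}$, and let $\chi$ be supported in $U$ and equal to $1$ near $\sigma$. Then $\la\psi,\Op(\chi)\psi'\ra$ is not negligible.
\end{proposition}

\begin{proof}
Suppose that it is negligible. By transversality, a symbol supported in $U$ is the sum of a multiple of $\chi$, a symbol vanishing on $\Lambda$, and a symbol vanishing on $\Lambda'$. Repeated use of \eqref{eq:ann} gives
\begin{equation}\label{eq:neg}
\la\psi,R\psi'\ra\approx0\quad\text{for all $R\in\cA$ supported in $U$.}
\end{equation}

\emph{Step 1: normal form.}
Choose Darboux coordinates $z=x+iy\in\C^d$ in which $U$ is a ball, $\Lambda=\{y=0\}$ and $\Lambda'=\{x=0\}$. There are self-adjoint $\hat x_j,\hat y_j\in\cA$ with these symbols that satisfy the canonical relations on $U$; in particular $[\hat x_j,\hat y_k]=i\hbar\delta_{jk}$. They are constructed order by order: by the Jacobi identity the leading error is a closed real $2$-form, and a primitive of it corrects the operators.

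We claim that there is $E\in\cA$, with symbol nowhere zero on $U$, such that $\hat y_jE\psi\approx0$ on $U$ for all $j$. Suppose that $\hat y_jE\psi=\hbar^lR_jE\psi$ on $U$. By \eqref{eq:ann} this holds with $l=1$ and $E=1$. Apply $\hat y_k$ and antisymmetrize. By \eqref{eq:ann}, the symbols of the $R_j$ form a closed $1$-form on $\Lambda\cap U$, say $d\varphi$. Multiply $E$ on the left by $\Op(e^{-i\varphi})$ if $l=1$, and by $1-i\hbar^{l-1}\Op(\varphi)$ if $l>1$. This increases $l$ by one. Asymptotic summation proves the claim.

Do the same for $\psi'$ and the $\hat x_j$. Put $w=E\psi$, $w'=E'\psi'$ and $a_j=\hat x_j+i\hat y_j$. On $U$ we have
\begin{equation}\label{eq:aw}
[a_j,a_k^*]\approx2\hbar\delta_{jk},\qquad a_jw\approx a_j^*w,\qquad a_jw'\approx-a_j^*w'.
\end{equation}

\emph{Step 2: the oscillator.}
Choose $\delta>0$ with $\{|z|^2\le4\delta\}\subset U$. Choose a self-adjoint $\cN\in\cA$ that equals $\sum a_j^*a_j$ on this ball and has symbol at least $4\delta$ outside it. Eigenvectors of $\cN$ with eigenvalue $\epsilon\le3\delta$ are uniformly microsupported in $\{|z|^2\le3\delta\}$. The Hilbert spaces have polynomially bounded dimension, so the same holds on the span of these eigenvectors. On this span
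\[
\textstyle\sum a_j^*a_j\approx\cN,\qquad \sum a_ja_j^*\approx\cN+2d\hbar,\qquad \cN a_j\approx a_j(\cN-2\hbar).
\]

For a unit eigenvector $e$ we have $\epsilon\approx\sum\|a_je\|^2$. If $\epsilon>\hbar^M$, then some $a_je$ is a quasimode, so there is an eigenvalue negligibly close to $\epsilon-2\hbar$. Descending $O(1/\hbar)$ times shows that $\epsilon$ is negligibly close to $2n\hbar$ for an integer $n\ge0$. Up to negligible terms, $a_j$ lowers $n$ by one.

Let $w_n,w'_n$ be the components of $w,w'$ in the $n$-th cluster of eigenvalues, with $w_{-1}=w'_{-1}=0$. From \eqref{eq:aw} we get, uniformly for $n\hbar\le\delta$,
\begin{equation}\label{eq:lad}
a_jw_{n+1}\approx a_j^*w_{n-1},\qquad a_jw'_{n+1}\approx-a_j^*w'_{n-1}.
\end{equation}
Put $p_n=\la w_n,w'_n\ra$. Pairing the two relations and summing over $j$ gives $(n+1)p_{n+1}\approx-(n-1+d)p_{n-1}$. Hence
\[
p_{2k+1}\approx0,\qquad p_{2k}\approx(-1)^k\tbinom{k+d/2-1}{k}\,p_0 .
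\]

Let $0\le\theta\le1$ be smooth, supported in $(-\delta,\delta)$, and equal to $1$ near $0$. Since $d$ is even, the binomial coefficient is a polynomial in $k$. Repeated summation by parts gives
\[
\la w,\theta(\cN)w'\ra\approx\sum_k\theta(4k\hbar)\,p_{2k}\approx\big(2^{-d/2}+o(1)\big)\,p_0 .
\]
The left side is negligible by \eqref{eq:neg}. So the $p_n$ are uniformly negligible.

\emph{Step 3: a second state on $\Lambda$.}
Rotate $w'$ through a right angle by setting
\[
w''=\sum_{n\hbar\le\delta}i^nw'_n,\qquad \phi=\theta(\cN)w''.
\]
By \eqref{eq:lad}, the vector $\hat y_jw''$ lies, up to a negligible term, in the clusters near the eigenvalue $2\delta$. So $\hat y_jw''\approx0$ on $B=\{|z|^2<\delta\}$. The norm $\|\phi\|=\|\theta(\cN)w'\|$ is bounded below, by Lemma~\ref{lem:states}(b).

We claim that
\begin{equation}\label{eq:orth}
\la R\psi,\phi\ra\to0\quad\text{for all }R\in\cA .
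\end{equation}
It suffices to show that $\la w,\Op(f)w''\ra\to0$ when $f$ is supported in $B$. Write
\[
f=\mathrm{const}\cdot\theta(|z|^2)+\textstyle\sum y_jf_j+\sum\partial_{x_j}h_j ,
\]
with all functions supported in $B$. The first term contributes a multiple of $\sum\theta(2n\hbar)i^np_n\approx0$, up to $O(\hbar)$. The other terms are the symbols of $\hat y_j\Op(f_j)$ and $\frac i\hbar[\hat y_j,\Op(h_j)]$. They contribute $O(\hbar)$, because $\hat y_j$ kills both $w$ and $w''$ on $B$. This proves \eqref{eq:orth}.

\emph{Step 4: no such state exists.}
Let $\alpha_1,\dots,\alpha_g$ bound a complete system of meridian discs of $\sH$. Put $Q=\sum_j(2[N]_q-\hat\alpha_j-\hat\alpha_j^*)$. Then $Q\psi=0$, and the symbol of $Q$ vanishes to second order on $\Lambda$. So on $U$
\[
Q=\textstyle\sum\Op(h_{jk})\hat y_j\hat y_k+\hbar\Op(h)+O(\hbar^2).
\]
Since $\hat y_j\hat y_k\psi=O(\hbar^2)$ on $U$, the function $h$ vanishes on $\Lambda\cap U$. We also have $\hat y_j\phi=O(\hbar)$ and $\hat y_j\hat y_k\phi=O(\hbar^2)$. Therefore $Q\phi=O(\hbar^2)$.

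Decompose the Hilbert space according to the colors $b_1,\dots,b_g$ on the curves $\alpha_j$. The operator $Q$ is scalar on each summand. On the alcove, $N-\operatorname{Re}\tr\exp(2\pi i\eta)\ge c|\eta|^2$ for some $c>0$. So the eigenvalue of $Q$ is at least $\hbar^2(c\sum|b_j|^2-c_1)$ for a constant $c_1$. Hence there is a constant $M$ such that the projection of $\phi$ to the summands with $\sum|b_j|^2\le M$ has norm bounded below.

For large $r$ these summands are spanned by a fixed finite set of spin networks in $\sH$. By Lemma~\ref{lem:states}(b) and the Peter--Weyl theorem, they can be chosen asymptotically orthonormal. Each of them has the form $R\psi$ with $R$ a skein. This contradicts \eqref{eq:orth}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Include among the $S_j$ a tuple $S^\partial$ of peripheral operators whose symbols determine the peripheral character. They can be drawn both in $\partial X\times I$ and in $\Sigma\times I$, and the cobordism $\sW$ intertwines the two actions.

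Let $f$ be a function of the corresponding coordinates that equals $1$ near the peripheral character of $\sigma$ and has small support. Up to a factor bounded above and below by powers of $r$, the number
\begin{equation}\label{eq:pair}
\la\psi,\Op(f)\psi'\ra
\end{equation}
is the invariant of $K\subset S^3$ colored by the vector $f(S^\partial)e_{r\xi}$. This vector does not depend on the knot. So $Z_K$ determines whether \eqref{eq:pair} is negligible.

The point $\sigma$ is isolated in $\Lambda\cap\Lambda'$, and it is the only point there with its peripheral character. By compactness it is the only point of $\Lambda\cap\Lambda'$ in the support of $f$, once this support is small. By Proposition~\ref{prop:nonv}, the sequence \eqref{eq:pair} is not negligible for $K$.

Suppose that $\pi'$ has no unitary representation with this peripheral character. Then, for $K'$, the sets $\Lambda$, $\Lambda'$ and a sufficiently small support of $f$ have no common point. So \eqref{eq:pair} is negligible for $K'$, a contradiction.\qed

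\section{Volume rigidity}\label{sec:vol}

For a closed oriented $3$-manifold $Y$ and $\sigma\colon\pi_1Y\to\SL_N(\C)$, let $\mathcal B(Y,\sigma)$ be the value of the Borel class on $[Y]$. It is constant in connected families of representations, and it vanishes on unitary ones. Put $\kappa_N=(N^3-N)/6$. We use two theorems.
\begin{itemize}
\item \cite[Theorem 1]{BBI}. If $Y$ is hyperbolic, then $|\mathcal B(Y,\sigma)|\le\kappa_N\vol Y$. The value $+\kappa_N\vol Y$ is attained exactly when $\sigma$ is projectively conjugate to $\iota$ composed with the holonomy.
\item \cite{FS}. If the volumes of a sequence of $\mathrm{PSL}_2(\C)$-representations of $\pi'$ tend to $\vol K'$, then after conjugation by isometries the sequence converges to the holonomy.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
Conjugate $\sigma^i$ so that it agrees with $\iota\rho_{c^i}$ on $P$. Take the Zariski closure of the pairs $(c^i,\sigma^i)$ in $C\times\mathrm{Hom}(\pi',\SL_N(\C))$. Let $D$ be an irreducible component that contains infinitely many of them. These pairs are dense in $D$, and $D$ dominates $C$. So the fibre $D_n$ over $c_n$ is nonempty for large $n$, and the union of these fibres is Zariski dense in $D$.

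Each $(c,\sigma)\in D$ defines a representation of the fundamental group of the closed manifold $X'\cup(-X)$. Its Borel invariant is constant on $D$. For almost all $i$ the meridian $\sigma^i(\mu)$ has distinct eigenvalues. The invariant Hermitian forms on the two halves are then diagonal in its eigenbasis. Conjugating $\sigma^i$ by a path of diagonal matrices deforms the glued representation to a unitary one. So the constant is zero.

If $c=c_n$, then $\sigma$ kills $\mu\lambda^n$. Attach the filling solid torus along the common boundary. The fundamental class of $X'\cup(-X)$ becomes $[Y'_n]-[Y_n]$, and therefore
\begin{equation}\label{eq:bor}
\mathcal B(Y'_n,\sigma)=\mathcal B(Y_n,\iota\rho_{c_n})=\kappa_N\vol Y_n\qquad\text{on }D_n .
\end{equation}
This proves (a).

In case (b), Equation~\eqref{eq:bor} shows that $\sigma$ is conjugate to $\iota\rho'_{c'_n}$ on $D_n$. There is no central ambiguity, because $Y'_n$ is a homology sphere. Comparing peripheral eigenvalues, the pairs $(u,v)$ at $c_n$ and $c'_n$ agree up to a common sign. The equation $u+nv=2\pi i$ fixes the sign. Since $u_n\to0$, the germs $v$ coincide and $(c_n,c'_n)\in\Delta$.

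Consider the points $(c,\sigma)\in D$ for which $\sigma$ has the character of some $\iota\rho'_{c'}$ with $(c,c')\in\Delta$. They form a dense constructible set. This set contains a nonempty open set, and hence infinitely many of the pairs $(c^i,\sigma^i)$.

In case (c), the quantity \eqref{eq:bor} is also the volume of $\sigma$ as a representation of $\pi'$ \cite[Lemma 2.5.4]{Dun}. By (a) and the hypothesis it tends to $\vol K'$. The discrete faithful characters are smooth points. So for large $n$ the characters from $D_n$ lie on components through them, and by density so do all characters from $D$. These components differ from the canonical curve only by complex conjugation and a sign. One of them contains infinitely many $\sigma^i$, so $K'$ is admissible.
\end{proof}

\section{Ortholengths and Legendre functions}\label{sec:leg}

Fix a large $n$, and write $Y_n=\Gamma_n\backslash\mathbb H^3$. Let the core geodesic lift to the axis $\mathsf a=(0,\infty)$. Its stabilizer $\Gamma_{\mathsf a}$ is generated by $\lambda\colon z\mapsto e^{v(u_n)}z$.

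For $g=\left(\begin{smallmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{smallmatrix}\right)\in\Gamma_n\setminus\Gamma_{\mathsf a}$, let $\delta_g$ be the complex distance between $\mathsf a$ and $g\mathsf a$. It satisfies $\operatorname{Re}\delta_g>0$ and $\cosh\delta_g=g_{11}g_{22}+g_{12}g_{21}$. Since $\nu$ is diagonal in this frame,
\begin{equation}\label{eq:Phi}
\Phi_g(u_n)=2\sinh^2(u_n/2)\cosh\delta_g .
\end{equation}
For $\xi=e^{-\delta}$ define
\[
Q_k(\xi)=\xi^{k+1}\int_{-1}^1\frac{(1-s^2)^k}{(1-\xi^2s^2)^{k+1}}\,ds .
\]
This is the Legendre function of the second kind at $\cosh\delta$.

\begin{lemma}\label{lem:leg}
For $k\ge2$, the line $\ell_k(c_n)$ is spanned by the class whose period along $\mu\lambda^n$ is $2\pi i$ and whose period along $\lambda$ is
\[
v(u_n)\pm2\sum_gQ_k(e^{-\delta_g}).
\]
The sum runs over the nontrivial double cosets of $\Gamma_{\mathsf a}$, and the sign is that of $\operatorname{Re}v(u_n)$.
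\end{lemma}

\begin{proof}
Realize $V_k$ as the tensors $p(\zeta)\partial_\zeta^k$ with $\deg p\le2k$. Its invariant bilinear form is given by $\la(\zeta-z)^{2k},p\ra=p(z)$. The zero weight vector is $\zeta^k$.

For a point off $\mathsf a$, let $z\in\C^*$ be the endpoint of the ray that leaves $\mathsf a$ orthogonally and passes through the point. The $V_k$-valued form
\[
\eta=(\zeta-z)^{2k}\,z^{-k-1}dz
\]
on $\mathbb H^3\setminus\mathsf a$ is closed and equivariant under diagonal matrices. At distance $R\ge1$ from $\mathsf a$, its norm in the $\SL_2(\C)$-invariant metrics is $O(e^{-(k+1)R})$. To see this, take $z=1$. The weight vector $(\zeta-1)^{2k}$ decays like $e^{-kR}$ along the ray, and $dz$ decays like $e^{-R}$.

There are $O(e^{2R})$ lifts of the core within distance $R$ of a given point. So for $k\ge2$ the series $\Theta=\sum_{g\in\Gamma_n/\Gamma_{\mathsf a}}g_*\eta$ converges absolutely. It defines a class in $H^1(\pi;V_k)$. We compute the periods of $\la\Theta,\zeta^k\ra$ on a small torus around the core.

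The term $g=1$ is $dz/z$. Its periods along $\mu\lambda^n$ and $\lambda$ are $2\pi i$ and $v(u_n)$. The remaining terms extend across the core, so they contribute nothing along $\mu\lambda^n$. Their integral along the core unfolds to a sum over double cosets.

If $g^{-1}\mathsf a$ runs from $\alpha$ to $\beta$, then $g^{-1}\zeta^k=\big((\zeta-\alpha)(\zeta-\beta)/(\alpha-\beta)\big)^k$. So the corresponding term is
\[
\int_\alpha^\beta\Big(\frac{(z-\alpha)(z-\beta)}{\alpha-\beta}\Big)^k\frac{dz}{z^{k+1}} .
\]
After a dilation, $\alpha=1/\beta=\tanh(\delta_g/2)$, and the path lies in $\operatorname{Re}z>0$. The substitution $z=(1-\xi s)/(1+\xi s)$, with $\xi=e^{-\delta_g}$, turns the integral into $2Q_k(\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C}]
By Lemma~\ref{lem:leg}, the sums $\sum_gQ_k(e^{-\delta_g})$ agree for the two knots for all $k\ge2$. Laplace's method gives
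\[
Q_k(\xi)\sim\sqrt{\pi/k}\;\xi^{k+1}(1-\xi^2)^{-1/2}.
\]
Also $|Q_k(\xi)|\le Q_k(|\xi|)=O(k^{-1/2}|\xi|^{k+1})$, uniformly on compact subsets of the unit disc, and $\sum_g|e^{-\delta_g}|^3<\infty$.

Suppose that the multisets $\{e^{-\delta_g}\}$ of the two knots differ. Let $\xi_1,\dots,\xi_l$ be the points of largest modulus at which the multiplicities differ. Then $\sum_j\gamma_j(\xi_j/|\xi_j|)^k\to0$ as $k\to\infty$, with all $\gamma_j\ne0$. This is impossible, by the Vandermonde determinant. So the multisets agree, and \eqref{eq:Phi} gives \eqref{eq:spec}.
\end{proof}

\section{Reconstruction of the knot}\label{sec:rec}

In this section we prove Theorem~\ref{thm:D} and assume its hypotheses.

Let $\mathbb K$ be the field of meromorphic germs at $u=0$. The family $\rho_{c(u)}$ embeds $\pi$ as a group $\Gamma\subset\mathrm{PGL}_2(\mathbb K)$. Let $\cS=\Gamma\nu\subset\mathfrak{sl}_2(\mathbb K)$. We equip $\mathfrak{sl}_2(\mathbb K)$ with the trace form; its special orthogonal group is $\mathrm{PGL}_2(\mathbb K)$.

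At $u=0$ the elements of $\cS$ correspond to the horoballs of an equivariant family. We choose these at mutual distance at least $1$. We have $\Phi_g(0)=-g_{21}^2$ in the frame \eqref{eq:uv}. This is nonzero for $g\notin P$, and $\log|\Phi_g(0)|$ is the distance between the two horoballs, up to an additive constant. In particular, only finitely many double cosets have $|\Phi_g(0)|$ below a given bound.

\subsection{Pairs}

\begin{lemma}\label{lem:pairs}
For every $g'\in\pi'\setminus P$ there is $g\in\pi\setminus P$ with $\Phi_g=\Phi'_{g'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:spec} there are $g_n$ with $\Phi_{g_n}(u_n)=\Phi'_{g'}(u_n)$. By \eqref{eq:Phi}, $\operatorname{Re}\delta_{g_n}=2\log|1/u_n|+O(1)$.

The Margulis tube around the core of $Y_n$ has radius $\log|1/u_n|+O(1)$, because the length of $\mu$ on its boundary converges to a positive limit. So, after its two radial end segments are removed, the orthogeodesic of $g_n$ has bounded length.

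By geometric convergence, $g_n$ can be chosen from a finite subset of $\pi$. One element occurs infinitely often, and the identity theorem applies.
\end{proof}

\subsection{Triples}

\begin{lemma}\label{lem:triples}
For distinct $\nu'_0,\nu'_1,\nu'_2\in\cS'$ there are $\nu_0,\nu_1,\nu_2\in\pm\cS$ with the same Gram matrix.
\end{lemma}

\begin{proof}
We may assume $\nu'_0=\nu$, $\nu'_1=g_1'^{-1}\nu$ and $\nu'_2=g'_2\nu$. Diagonalize $\mu$ over $\mathbb K$, so that $\nu=\mathrm{diag}(s,-s)$ with $s=\sinh(u/2)$. Write $\nu'_i=\left(\begin{smallmatrix}h'_i&e'_i\\f'_i&-h'_i\end{smallmatrix}\right)$. Then $h_i'^2+e'_if'_i=s^2$. For $i=1,2$ the germ $h'_i$ has a pole at $0$, so $h'_i,e'_i,f'_i\neq0$. For integers $a$,
\begin{equation}\label{eq:fam}
\Phi'_{g'_1\mu^ag'_2}=2h'_1h'_2+f'_1e'_2\,e^{au}+e'_1f'_2\,e^{-au}.
\end{equation}
For large $a>0$, let $\gamma_a\in\pi$ match this function, as in Lemma~\ref{lem:pairs}.

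We first determine the shape of $\gamma_a$. At $u=0$ the function \eqref{eq:fam} is a quadratic polynomial in $a$. So the geodesic segment between the horoballs of $\nu$ and $\gamma_a\nu$ has length $2\log a+O(1)$. At a fixed small generic $u>0$ the function grows exponentially in $a$. So every element of $P\gamma_aP$ has word length at least a constant times $a$.

Suppose that the segment crosses $j$ other horoballs, with horospherical displacements $t_1\ge\dots\ge t_j$. Replacing these excursions by horospherical paths bounds the word length. We obtain
\[
j+2\sum\log^+t_i\le2\log a+O(1),\qquad \sum t_i\ge\mathrm{const}\cdot a .
\]
Thus $t_1\ge\mathrm{const}\cdot a/\log a$. The first inequality then gives $j=O(\log\log a)$ and $t_2=O(\log a)$. The second now gives $t_1\ge\mathrm{const}\cdot a$. Hence the segment has bounded length outside a single excursion.

Along a subsequence we can therefore take $\gamma_a=g_1\mu^{p_a}\lambda^{q_a}g_2$, with fixed $g_1,g_2\notin P$. Put $\nu_1=g_1^{-1}\nu$ and $\nu_2=g_2\nu$, with entries $h_i,e_i,f_i$. Then \eqref{eq:fam} equals
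\[
2h_1h_2+f_1e_2\,e^{p_au+q_av}+e_1f_2\,e^{-p_au-q_av}.
\]

Work on a small disc in $\operatorname{Re}u>0$ where the coefficients have no zeros or poles and $dv/du\notin\R$. There \eqref{eq:fam} tends to infinity. After passing to a subsequence, and inverting $\gamma_a$ if necessary, we have $|e^{p_au+q_av}|\to\infty$ on this disc. Then $e^{(p_a-a)u+q_av}$ converges uniformly to a function without zeros. So its logarithmic derivative $p_a-a+q_a\,dv/du$ converges. The integers $p_a-a$ and $q_a$ are thus eventually constant, and we absorb them into $g_1$.

Comparing coefficients gives
\[
h_1h_2=h'_1h'_2,\qquad f_1e_2=f'_1e'_2,\qquad e_1f_2=e'_1f'_2 .
\]
So $\tr\nu_1\nu_2=\tr\nu'_1\nu'_2$, and $(s^2-h_1^2)(s^2-h_2^2)=(s^2-h_1'^2)(s^2-h_2'^2)$. After possibly exchanging $\nu_1$ and $\nu_2$, it follows that $(h_1,h_2)=\pm(h'_1,h'_2)$. Take $\nu_0=\pm\nu$, with the same sign.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
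Two distinct elements of $\cS'$ span a nondegenerate plane. So an element of $\mathrm{PGL}_2(\mathbb K)$ is determined by their images. The pairs in $\pm\cS$ with a given inner product form finitely many $\Gamma$-orbits. Therefore
\begin{equation}\label{eq:fin}
\text{the elements that map a given pair of distinct points of $\cS'$ into $\pm\cS$ form finitely many cosets $\Gamma f$.}
\end{equation}

Fix one such pair, and let $\Gamma f_1,\dots,\Gamma f_l$ be its cosets. By Lemma~\ref{lem:triples} and Witt's theorem, any triple containing this pair is mapped into $\pm\cS$ by an isometry. Changing its sign if needed, we may take the isometry in $\mathrm{PGL}_2(\mathbb K)$. So every element of $\cS'$ is mapped into $\pm\cS$ by some $f_i$.

Choose $l+1$ distinct elements of $\cS'$. For each $\gamma\in\Gamma'$ there is an $i$ such that $f_i\gamma$ maps two of them into $\pm\cS$. By \eqref{eq:fin}, the group $\Gamma'$ is covered by finitely many sets $f_i^{-1}\Gamma f$. If such a set meets $\Gamma'$, it does so in a coset of $\Gamma'\cap f_i^{-1}\Gamma f_i$. By B.~H.~Neumann's lemma \cite{Neu}, one of these subgroups has finite index in $\Gamma'$.

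Scale the corresponding matrix $f_i$ so that it is holomorphic and nonzero at $u=0$. The kernel of $f_i(0)$ is invariant under a lattice, so it is zero. We may therefore replace $\Gamma'$ by $f_i\Gamma'f_i^{-1}$, and assume that $\Gamma\cap\Gamma'$ has finite index in $\Gamma'$.

Let $\mu'\in\Gamma'$ be any meridian. A power of $\mu'$ lies in $\Gamma$ and is parabolic at $u=0$, so it lies in $gPg^{-1}$ for some $g\in\Gamma$. Over $\mathbb K$ the centralizer of this power is a torus, which contains both $\mu'$ and $g\mu g^{-1}$. Both have eigenvalue ratio $e^{\pm u}$, so $\mu'=g\mu^{\pm1}g^{-1}$.

Meridians generate $\Gamma'$, so $\Gamma'\subset\Gamma$ and $\vol K'\ge\vol K$. By symmetry the volumes are equal, and $\Gamma'=\Gamma$. At $u=0$ this gives an orientation-preserving isometry of the complements that preserves the meridian slope. It induces an orientation-preserving homeomorphism of $S^3$ that takes $K'$ to $K$.\qed

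\section{Highly twisted knots are admissible}\label{sec:ex}

Let $\Pi$ be a convex polytope in $\R^3$ with $t$ edges. Its medial graph is a link projection, whose regions correspond to the vertices and facets of $\Pi$. Replace the $i$-th crossing by a twist region with $n_i\in\mathbb Z$ full twists and possibly one more crossing. Fix the directions and parities of the twist regions so that the result is a knot $K(n_1,\dots,n_t)$.

\begin{proposition}\label{prop:ex}
The knot $K(n_1,\dots,n_t)$ is admissible if each $|n_i|$ is large enough in terms of $\Pi$ and $n_1,\dots,n_{i-1}$.
\end{proposition}

These knots arise by $1/n_i$ filling of the crossing circles of a fully augmented link $\mathcal L$. This link is hyperbolic, and its crossing discs are totally geodesic thrice-punctured spheres \cite{Pur}. Call a hyperbolic link admissible if the $\SU(2)$-characters are Zariski dense in its canonical component.

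\begin{lemma}\label{lem:twist}
Let $M,L$ be the meridian and longitude eigenvalues of an unknotted component of an admissible link. Suppose that they are algebraically independent on the canonical component. Then the $1/n$ filling of this component is admissible for all large $|n|$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ be the canonical component with $M$ and $L$ adjoined. Factor the map $(M,L)$ as
\[
\mathcal Y\dashrightarrow\mathcal W\to\mathbb G\to(\C^*)^2 .
\]
Here the first map has irreducible generic fibres, the second is finite, and the third is an isogeny of tori of maximal degree. Then $\mathcal W$ stays irreducible under pullback by every isogeny of $\mathbb G$. The toric Bertini theorem \cite{Zan,FMZ} says that, for almost all one-dimensional subtori of $\mathbb G$, every coset has irreducible preimage in $\mathcal W$.

Shrink $\mathcal Y$ so that it is smooth over $\mathbb G$ and has irreducible fibres over $\mathcal W$. This removes only finitely many hypersurfaces. Up to a sign twist, the canonical component of the filling is a component of $\{ML^n=\pm1\}$. So for large $|n|$ it is the whole preimage of a torsion coset in $\mathbb G$.

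The unitary points contain a totally real submanifold of $\mathcal Y$ of full dimension. It submerses onto an open subset of the compact torus of $\mathbb G$. For large $|n|$ the coset meets this open set in an arc. The unitary points over this arc are Zariski dense in the preimage of the coset.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Cutting the exterior of $\mathcal L$ along the crossing discs leaves a handlebody. By the Dehn presentation, a representation of its group is given by one matrix $w_F\in\SL_2(\C)$ for each region $F$. The meridian between adjacent regions $F$ and $G$ is $w_Fw_G^{-1}$. View the $w_F$ as unit vectors in $\C^4$ for the quadratic form $\det$; the real unit vectors form $\SU(2)$.

\emph{The link $\mathcal L$ is admissible.} We construct the vectors one at a time, as in \cite{LSS}. The adjacency graph of the regions is simple, planar and bipartite. So we can order the regions so that each has at most three earlier neighbors.

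Let $\cZ_j$ be the variety of tuples $(x,w_1,\dots,w_j)$ with two properties: adjacent vectors have inner product $x/2$, and each vector and its earlier neighbors are linearly independent. The maps $\cZ_j\to\cZ_{j-1}$ are smooth. The holonomy gives a point of the last variety $\cZ$, because the identity and three pairwise noncommuting parabolics are linearly independent.

At $x=0$, the lines spanned by the vectors form a dense subset of an iterated projective bundle $\Omega_j$. This bundle is irreducible and has dense real points. The homogeneous coordinates of the vertices and facets of $\Pi$ give a real configuration in which any three neighbors of a region are independent. So, at a generic point of $\Omega_{j-1}$, the earlier neighbors of $w_j$ have an invertible Gram matrix.

Over a Zariski open set containing such points, the choices of $w_j$ form a locally trivial family of nondegenerate quadrics. By induction, every component of $\cZ_j$ has a slice $\{x=0\}$ that dominates $\Omega_j$. Hence every component of $\cZ$ has a smooth real point, and so its unitary points are Zariski dense.

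The two copies of a crossing disc have the same three boundary traces. So points of $\cZ$ near the holonomy extend to the link group, and the canonical component dominates the characters of a component of $\cZ$. The extension of a generic unitary point is unitary, since each gluing matrix conjugates two irreducible unitary representations.

\emph{The eigenvalues are independent.} Let $F,F'$ be the regions flanking a twist region, and let $G,G'$ be the regions at its ends. The longitude of the crossing circle is $l=w_Fw_{F'}^{-1}$. Without a half twist, its meridian commutes with $l$ and conjugates $b=w_Fw_G^{-1}$ to $b'=w_Fw_{G'}^{-1}$. Computing commutators in an eigenbasis of $l$ gives
\begin{equation}\label{eq:shape}
\Big(\frac{M-M^{-1}}{L-L^{-1}}\Big)^2=\frac{\tr(b^{-1}b')-2}{\tr[b,l]-2}=\frac{\tr(b^{-1}b')-2}{(\tr l-2)(\tr l+2-x^2)} .
\end{equation}
When the crossing circle is a complete cusp, $\tr l=-2$, and the left side becomes the square of its shape. A half twist only shifts this shape by a constant.

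For $0\le\varphi<\pi/2$, the Andreev--Thurston theorem \cite{Thu,MR} gives a pattern of circles indexed by the regions. Adjacent circles meet at angle $\varphi$, flanking circles are tangent, and all other pairs are disjoint. The pattern depends analytically on $\varphi$, and at $\varphi=0$ it gives the holonomy \cite{Pur}. The unit normals of the circles, with signs alternating as on a checkerboard, give representations with
\[
x=2\cos\varphi,\qquad \tr l=-2,\qquad \tr(b^{-1}b')\le-2 .
\]
So \eqref{eq:shape} is unbounded as $\varphi\to\pi/2$. Thus the shape of each crossing circle varies with $x$ when all crossing circles are kept complete.

This variation persists when some of the other crossing circles are filled along long slopes, since the filling loci converge to the complete locus. It forces $M$ and $L$ to be algebraically independent. Applying Lemma~\ref{lem:twist} $t$ times completes the proof.
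\end{proof}

\end{document}
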